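# Exact long-distance expansions of Painlevé tau functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The tau functions of Painlevé I–V are expected to have Fourier expansions at $t=\infty$ whose coefficients are formal series, known as irregular conformal blocks or strong-coupling partition functions. We prove all ten such expansions, for all parameter values, and show that they are exact. The blocks are Borel summable, their sums are entire in $\log t$, and the Fourier series of the sums converges to a tau function for every $t\ne0$. We also prove Borel summability of the genus expansion for small 't Hooft parameters, and compute the Stokes jump of the Painlevé V conformal block.

## 1. Introduction

### 1.1. The problem and previous results

Shimomura [S] constructed the general solution of the Painlevé V Schlesinger system near $t=i\infty$, computed its monodromy, and found the first terms of its tau function. He noted that the full expansion seemed difficult to derive [S, Remark 2.7].

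That expansion belongs to a family of conjectures, due to Its–Lisovyy–Tykhyy [ILT] for PIII($D_8$), Nagoya [N] for PIV and PV, and Bonelli–Lisovyy–Maruyoshi–Sciarappa–Tanzini [BLMST] in general. They assert that, on each ray where solutions are asymptotically trigonometric,
$$\tau(t)\simeq\sum_{n\in\mathbb Z}q^n\,\mathcal Z(\nu+n;t).$$
Here $\mathcal Z$ is a product of Barnes functions, an elementary factor and a formal power series. One wants to know whether this holds to all orders, and whether it can be summed to an exact formula. The best previous results I know are the following.

* **Formal identities.** Iwaki [I] constructed a formal PI tau function of this shape by topological recursion; see also [IILZ]. Nagoya and Nakagawa [NN] proved one PIV and one PV expansion as formal series, with $c=1$ Virasoro blocks as coefficients. Both PII expansions are still stated as conjectural in [ILTZ, §2.2].
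* **Local analytic results.** Takano [T], Yoshida [Y] and Shimomura [S] represent two-parameter solutions by convergent series near infinity, and Bittmann [B] proves summability of the corresponding normalizing maps. These results do not give the Fourier structure. The summability theorems of [W] concern a different class, the solutions given by power series in $\hbar$.
* **Exactness.** Lisovyy, Nagoya and Roussillon [LNR, §1.4.2] treat the PV series as asymptotic, and suggest that it might define exact blocks. For PI, Borel summability and convergence of the Fourier series are assumptions in [IM, IT].

### 1.2. Results

Write the Painlevé equations in sigma form:
$$(t^\chi\ddot\sigma)^2=F(p,w),\qquad \sigma=t^\chi\dot\tau/\tau,\quad p=\dot\sigma,\quad w=\sigma-t\dot\sigma. \tag{1}$$
Here $\chi=0$ for PI, PII and PIV, and $\chi=1$ for PIII and PV. We require solutions to satisfy also the third-order equation obtained by differentiating (1) and cancelling $\ddot\sigma$. This is automatic unless $\sigma$ is affine.

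Each row of Table 1 specifies a variable $s=\mathrm{const}\cdot t^d$, a number $h$ and a polynomial $P$. For PIV and PV we normalize $\sum\theta_j=0$. The trigonometric rays are those on which $s$ is imaginary, for any branch of $s$. The remaining rays of PIII($D_6$) follow from $(t,\theta_2)\mapsto(-t,-\theta_2)$.

**Table 1.**

| Equation | $F(p,w)$ | $s$ | $h$ | $P(\nu)$ |
|---|---|---|---|---|
| I | $2w-4p^3$ | $s^4=-30(4t/5)^5$ | $-5/72$ | $\nu/60$ |
| IIa | $2pw-4p^3+\theta^2$ | $s^2=-8t^3/9$ | $0$ | $(\nu^2-\theta^2)/36$ |
| IIb | same | $s^2=4t^3/9$ | $-3/16$ | $\nu/12$ |
| III($D_8$) | $4p^2w-4p$ | $8t^{1/4}$ | $-1/8$ | $-\nu/4$ |
| III($D_7$) | $4p^2w-4\theta p+1$ | $3\sqrt3\,(2t)^{1/3}$ | $-1/12$ | $-(\nu+\theta/\sqrt3)/12$ |
| III($D_6$) | $(4p^2-1)w-4\theta_1\theta_2p+\theta_1^2+\theta_2^2$ | $s^2=-16t$ | $-1/16$ | $\nu^2/4-(\theta_1-\theta_2)^2/16$ |
| IVa | $w^2-4\prod_1^3(p-\theta_j)$ | $t^2/2$ | $0$ | $\frac18\prod_1^3(\nu-\theta_j)$ |
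| IVb | same | $it^2/\sqrt{12}$ | $-2/9$ | $\nu/6$ |
| Va | $(w+2p^2)^2-4\prod_1^4(p-\theta_j)$ | $t$ | $0$ | $\prod_1^4(\nu-\theta_j)$ |
| Vb | same | $it/2$ | $-1/4$ | $\nu/4$ |

Write $P(\nu)=c\prod_{j=1}^k(\nu-m_j)$. With $G$ the Barnes function and the principal value of $\log c$, put
$$C(\nu)=c^{\nu^2/2}(2\pi)^{-k\nu/2}\prod_{j=1}^kG(1+\nu-m_j).$$
Then $C(\nu+1)C(\nu-1)=P(\nu)C(\nu)^2$.

**Theorem 1.** *For each row there are a quadratic polynomial $\phi(\nu)=-k\nu^2/2+\cdots$ and a formal series $B(\nu,\theta;s)\in1+s^{-1}\mathbb C[\nu,\theta][[s^{-1}]]$ with the following properties.*

*(a) $B$ is Borel summable in every non-real direction. Let $B^\pm$ be its sum on $|\arg s\mp\pi/2|<\pi$. The functions*
$$Z^\pm(\nu;s)=s^{\phi(\nu)}e^{hs^2/2+\nu s}B^\pm(\nu,\theta;s)$$
*extend to entire functions of $(\log s,\nu,\theta)$.*

*(b) The series*
$$\mathcal T^\pm(\nu,q;s)=\sum_{n\in\mathbb Z}q^n\,C(\nu+n)\,Z^\pm(\nu+n;s) \tag{2}$$
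*converges absolutely and locally uniformly for all $(\log s,\nu,\theta)$ and all $q\neq0$. Its sum is a tau function of (1).*

*(c) With $B$ in place of $B^\pm$, the series (2) solves (1) formally, and this determines $\phi$ and $B$. It is the complete asymptotic expansion of $\mathcal T^\pm$ as $s\to\pm i\infty$.*

*(d) Let $\tau$ be a tau function and $L=\log\tau-hs^2/2$. Suppose that $L_s/s$, $L_{ss}$ and $L_{sss}$ tend to $0$ along some sequence $s\to\pm i\infty$. Then $\tau$ is a constant multiple of some $\mathcal T^\pm(\nu,q;s)$, or of a series (16) below with $\nu-m_j\in\mathbb Z$ for some $j$.*

By [NN] and the uniqueness proved in §5.4, $B$ is the normalized $c=1$ irregular Virasoro block in rows IVa and Va. These conformal blocks are therefore Borel summable, and their Fourier expansions are exact.

**Theorem 2 (genus expansion).** *In every row, the coefficient of $s^{-j}$ in $\log B$ has degree at most $j+2$ and parity $(-1)^j$ in $(\nu,\theta)$. Hence*
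$$\log B(s\lambda,s\mu;s)=\sum_{j\ge0}s^{2-2j}\mathcal F_j(\lambda,\mu).$$
*For each $\delta>0$ there is a neighbourhood of $(\lambda,\mu)=0$ on which all the $\mathcal F_j$ converge and this series is Borel summable in all directions at angle greater than $\delta$ from the real axis. Its sums are $\log B^\pm(s\lambda,s\mu;s)$.*

**Theorem 3 (Stokes jump).** *In row Va, for all $\nu,\theta,t$ and $0<|q|<1$,*
$$\mathcal T^+(\nu,q;t)=e^{\operatorname{Li}_2(q)/2\pi i}\;\mathcal T^-\Big(\nu-\frac{\log(1-q)}{2\pi i},\,q;\,t\Big). \tag{3}$$
*Put $\mathcal Z^\pm=CZ^\pm$ and define polynomials $Q_n$ by $\sum Q_n(x)q^n=\exp\frac{\operatorname{Li}_2(q)-x\log(1-q)}{2\pi i}$. Then, as a convergent series,*
$$\mathcal Z^+(\nu;t)=\sum_{n\ge0}Q_n(\partial_\nu)\,\mathcal Z^-(\nu-n;t). \tag{4}$$

Formula (3) has the form that Iwaki and Mariño [IM] derived for PI under analytic assumptions. Stokes transformations for other central charges are constructed in [LR] by confluence of the crossing kernel.

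Theorem 2 is local in $\lambda$, so it does not cover all the spectral curves considered in [IM, IT]. I also do not compute the connection constants of [LNR, Conjecture D].

### 1.3. Method

The proofs of Theorems 1 and 2 use neither a Lax pair nor conformal field theory. We first sum the two-parameter solution near a saddle point of the limiting autonomous equation, using a Borel-plane version of the algebra of double series in [S]. We then follow the solution once around the homoclinic loop of that saddle. It returns with $\nu$ replaced by exactly $\nu+1$, which gives the Fourier structure. Continuing transseries through an array of poles is an idea of Costin and Costin [CC].

Two classical facts make the result global.

* **The Painlevé property.** Every tau function of (1) is entire in $\log t$ [O, OKSO].
* **Hartogs' lemma.** Suppose $f(z,\xi)$ is holomorphic on the product of a domain and a disc, and extends to an entire function of $\xi$ for each $z$. Then the extension is jointly holomorphic.

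Theorem 3 also uses Shimomura's monodromy formulas.

## 2. One system for the ten cases

A prime denotes $d/ds$. Put $\epsilon=1/s$ and $\mu=\theta/s$. Define $H,z,r,\Phi$ by
$$\sigma=t^\chi\dot s\,sH,\qquad p=t^\chi\dot s^2z,\qquad \dot p=t^\chi\dot s^3r,\qquad F=t^{4\chi}\dot s^6\,\Phi(z,H,\mu).$$
Let
$$\beta=\frac{\chi+d-1}{d},\qquad \alpha=\frac{\chi+2d-2}{d},\qquad z_0=(1+\beta)h.$$
With $v=H-dz$, substitution gives Table 2. Paired entries refer to rows a and b.

**Table 2.**

| Equation | $\Phi$ | $\gamma$ | $\beta$ | $\alpha$ |
|---|---|---|---|---|
| I | $-4z^3-v/15$ | | $1/5$ | $2/5$ |
| II | $-4z^3+\gamma zv+\gamma^2\mu^2/4$ | $-2/3;\ 4/3$ | $1/3$ | $2/3$ |
| III($D_8$) | $16z^2v-z/4$ | | $1$ | $-2$ |
| III($D_7$) | $12z^2v+1/108-2\mu z/\sqrt3$ | | $1$ | $-1$ |
| III($D_6$) | $(8z^2-1/8)v+4\mu_1\mu_2z+(\mu_1^2+\mu_2^2)/4$ | | $1$ | $0$ |
| IV | $\gamma^2v^2-4\prod(z-\gamma\mu_j)$ | $1/2;\ -i\sqrt3/2$ | $1/2$ | $1$ |
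| V | $\gamma^{-2}[(v+2\gamma^2z^2)^2-4\prod(\gamma z-\mu_j)]$ | $1;\ i/2$ | $1$ | $1$ |

Set $u=z-z_0$ and $E=H-h$, so that $(\log\tau)'=hs+sE$. Expanding the entries of Table 2 gives three properties.

**(P1)** We have $\Phi=u^2-4u^3+L_0+2L_1u+\cdots$, where $L_0,L_1$ are linear forms in $(E,\mu)$. The omitted terms lie in the ideal $(E,\mu)u^2+(E,\mu)^2$. Moreover
$$\beta E+L_1+3L_0=0,\qquad 2(\alpha+\beta)+3\partial_EL_0=k .$$

**(P2)** Let $V(E,\mu)$ be the value of $\Phi$ at its critical point near $u=0$. Then $V=-4P(E,\mu)+(\text{terms of degree}>k)$, where $P(\nu,\theta)$ is regarded as a homogeneous polynomial of degree $k$.

**(P3)** If $k\ge2$ then $\alpha z_0=0$. If $k=4$ then $\alpha=1$.

For example, in row Va we have $\Phi=(E-u+2u^2)^2-4\prod(u-\mu_j)$. Thus $L_0=0$, $L_1=-E$, and the critical point is $u=E+\cdots$.

Let $K=r^2-\Phi$, and consider the system
$$u'=r-\alpha\epsilon(z_0+u),\qquad r'=\tfrac12\Phi_u-(\alpha+\beta)\epsilon r,\qquad E'=\epsilon\big(u-(1+\beta)E+3K\big), \tag{5}$$
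together with $\mu'=-\epsilon\mu$ and $\epsilon'=-\epsilon^2$.

Without the term $3K$, this is the third-order sigma equation, which has the first integral $s^{2(\alpha+\beta)}K$. The added term allows all ten cases to be treated together. With it,
$$K'=-\epsilon\big(2\alpha+2\beta+3\Phi_E\big)K, \tag{6}$$
and the bracket equals $k$ at the origin. The solutions of (1) are exactly the solutions of (5) with $K=0$.

## 3. A normal form

For coordinates $x,y$, let $\langle\cdot\rangle$ denote the average over $(x,y)\mapsto(e^{i\varphi}x,e^{-i\varphi}y)$. Put $I=xy$ and $\mathcal J=x\partial_x-y\partial_y$. The symbol $O_2$ denotes terms of degree at least two in $I$ and the variables other than $x,y$.

**Lemma 1.** *For every $N\ge5$ there are holomorphic coordinates $(x,y,\lambda,\mu,\epsilon)$ centred at the origin in which (5) reads*
$$x'=(\omega-\tfrac k2\epsilon)x+O(\epsilon^N),\quad y'=(-\omega-\tfrac k2\epsilon)y+O(\epsilon^N),\quad \lambda'=-\epsilon\lambda+O(\epsilon^N), \tag{7}$$
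*where $\omega=\omega(I,\lambda,\mu,\epsilon)$ and $\omega(0)=1$. Moreover:*

*(i) $u\equiv x+y$ and $r\equiv x-y$ modulo $\lambda,\mu,\epsilon$ and quadratic terms;*

*(ii) $E=E_0(I,\lambda,\mu,\epsilon)+\epsilon E_1$, with $E_0=\lambda+O_2$ and $\langle E_1\rangle=0$.*

*Proof.* **Step 1: $\epsilon=0$.** Write $\Phi=V+U^2$, with $U=u+L_1+\cdots$ holomorphic. Put $x=(U+r)/2$ and $y=(U-r)/2$. Then $K=-4I-V$, and the vector field at $\epsilon=0$ is $U_u\mathcal J$.

Put $\omega=\langle1/U_u\rangle^{-1}$, and solve $\mathcal Jf=\omega/U_u-1$ with $\langle f\rangle=0$. Replacing $(x,y)$ by $(xe^f,ye^{-f})$ turns the field into $\omega\mathcal J$.

**Step 2: averaging.** A change $\mathrm{id}+\epsilon^j\xi$ of $(x,y,E)$ alters the coefficient of $\epsilon^j$ in the field by plus or minus
$$[\omega\mathcal J,\xi]=\omega[\mathcal J,\xi]-\xi(\omega)\mathcal J.$$
The first operator on the right is invertible on fields of zero average, since $\operatorname{ad}\mathcal J$ has nonzero integer eigenvalues there. The second commutes with it and has square zero. So a unique $\xi$ of zero average replaces that coefficient by its average.

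Do this for $1\le j<N$. Modulo $\epsilon^N$ the field is now rotation invariant. It induces on $(I,E,\mu,\epsilon)$ a field $\epsilon\mathcal V$, where
$$\mathcal V=v_1I\partial_I+v_2\partial_E-\mu\partial_\mu-\epsilon\partial_\epsilon .$$

We claim that $v_1(0)=-k$ and $v_2=-E+O_2$. At $\epsilon=0$, the function $\frac12\Phi_u=\omega\mathcal Jr$ has zero average. By (P1), this gives
$$\langle u\rangle=6\langle u^2\rangle-L_1+O_2=12I-L_1+O_2.$$
Also $K=-4I-L_0+O_2$. Hence, at $\epsilon=0$,
$$v_2=\langle u\rangle-(1+\beta)E+3K=-E+O_2 .$$
By (6), $\mathcal VK=-kK+O_2$ at $\epsilon=0$. Comparing coefficients of $I$ gives $v_1(0)=-k$.

Finally, the involution $(r,\epsilon)\mapsto(-r,-\epsilon)$ reverses the field (5). It commutes with all the changes made so far, by their uniqueness. So $v_2$ is even in $\epsilon$ and has no term linear in $\epsilon$. This proves the claim.

**Step 3: the slow variables.** Near the origin, the flow $\Psi_T$ of $\mathcal V$ is $O(e^{-3T/4})$. Therefore
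$$\lambda=E+\int_0^\infty e^T(v_2+E)\circ\Psi_T\,dT,\qquad \eta=\int_0^\infty(v_1+k)\circ\Psi_T\,dT$$
are holomorphic. They satisfy $\lambda=E+O_2$, $\mathcal V\lambda=-\lambda$ and $\mathcal V\eta=-v_1-k$. Multiplying $x$ and $y$ by $e^{\eta/2}$ gives (7).

Property (i) comes from Step 1. Property (ii) holds because Step 2 changed $E$ by $\epsilon$ times a function of zero average, plus $O(\epsilon^2)$. ∎

Except in §5.4, we take $N=5$.

## 4. Borel summation near the saddle

### 4.1. Two Banach algebras

Fix a small $\delta>0$, and let
$$S=\{|\zeta|<\tfrac12\}\cup\{|\sin\arg\zeta|>\sin\delta\}.$$
For $f=\sum f_j\epsilon^j$ put $\hat f=\sum_{j\ge1}f_j\zeta^{j-1}/(j-1)!$. Let $\mathcal B=\mathcal B_R$ consist of the $f$ for which $\hat f$ is holomorphic on $S$ and
$$\|f\|=|f_0|+\sup_\varphi\int_{S\cap e^{i\varphi}\mathbb R_+}|\hat f(\zeta)|\,e^{-R|\zeta|}\,|d\zeta|<\infty .$$
Products correspond to convolution along rays, so the norm is submultiplicative. It controls local area integrals of $|\hat f|$, hence local suprema, so $\mathcal B$ is complete. Note that $\|\epsilon\|=1/R$.

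Let $\Sigma^\pm=\{|\arg s\mp\pi/2|\le\pi-2\delta\}$ and $c_\delta=\sin(\delta/2)$. For $s\in\Sigma^\pm$ with $c_\delta|s|\ge R$, the Laplace integral along a suitable ray defines the Borel sum $f^\pm(s)$. It is multiplicative in $f$, and $|f^\pm(s)|\le\|f\|$.

Let $\rho>0$ be small and $R\ge1/\rho$. Take parameters with
$$|\nu|,|\theta|<\rho R,\qquad |\Pi|<\rho^2R^k. \tag{8}$$
Every element of $\hat{\mathcal A}=\mathbb C[[X,Y,\epsilon]]/(XY-\Pi\epsilon^k)$ is uniquely of the form
$$f=\sum_{n\ge0}f_{[n]}X^n+\sum_{n\ge1}f_{[-n]}Y^n,\qquad f_{[n]}\in\mathbb C[[\epsilon]].$$
We call $f_{[n]}$ the $n$-th mode. Let $\mathcal A$ be the subspace on which $\|f\|=\sum\rho^{|n|}\|f_{[n]}\|$ is finite. It is a Banach algebra because $\|\Pi\epsilon^k\|\le\rho^2$. We give $\epsilon^j\mathcal A$ the norm $\|\epsilon^{-j}f\|$.

Put $\omega_0=\omega(\Pi\epsilon^k,\nu\epsilon,\theta\epsilon,\epsilon)$, so that $\|\omega_0-1\|=O(\rho)$. Extend $\partial_s$ to a derivation $D$ of $\hat{\mathcal A}$ by
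$$DX=(\omega_0-\tfrac k2\epsilon)X,\qquad DY=(-\omega_0-\tfrac k2\epsilon)Y. \tag{9}$$
Let $D_\pm=D\mp\omega_0+\frac k2\epsilon$. The constants in the norm estimates below may depend on $\delta$. They do not depend on $\rho$, $R$ or the parameters in (8).

**Lemma 2.** *Each of $D$, $D+\epsilon$ and $D_\pm$ has a bounded right inverse $\epsilon^{j+1}\mathcal A\to\epsilon^j\mathcal A$ for $j=3,4$. Also, $D$ has a bounded inverse on the nonzero modes of $\mathcal A$, and from $\epsilon^2\mathcal B$ to $\epsilon\mathcal B$ on the zero mode.*

*Proof.* On each mode, each operator has the form $\partial_s+n\omega_0+\varkappa\epsilon$. Either $n$ is a nonzero integer and $\varkappa=O(|n|)$, or $n=0$ and $\varkappa\in\{0,1\}$.

In the first case, $(\partial_s+n)^{-1}$ divides $f_0$ by $n$ and $\hat f$ by $n-\zeta$, so its norm is $O(1/|n|)$. Conjugation by $\epsilon^j$ only shifts $\varkappa$ by $j$. The remaining terms have norm $O(\rho|n|)$, and a Neumann series applies.

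In the second case, the equation $(\partial_s+\varkappa\epsilon)(\epsilon^jf)=\epsilon^{j+1}g$ with $j>\varkappa$ is solved by
$$f_0=-\frac{g_0}{j-\varkappa},\qquad \hat f(\zeta)=-\int_0^1T^{j-\varkappa}\hat g(T\zeta)\,dT .$$
This gives $\|f\|\le\|g\|$. ∎

### 4.2. The summable solution

**Proposition 3.** *There are $M$ and $R_0$ such that, for $R\ge R_0$ and parameters in (8), system (7) with derivation $D$ and $\mu=\theta\epsilon$ has a solution*
$$(x,y,\lambda)=(X,Y,\nu\epsilon)+\xi,\qquad \xi\in(\epsilon^3\mathcal A)^3,\quad\|\epsilon^{-3}\xi\|\le M .$$
*It is holomorphic in the parameters. As a formal series it is independent of $R$ and $\delta$, and its coefficients are polynomials in $(\nu,\theta,\Pi)$.*

*Proof.* Put $\Lambda(\xi)=\omega_I(X\xi_2+Y\xi_1)+\omega_\lambda\xi_3$, with the derivatives evaluated at the same point as $\omega_0$. The equations become
$$D_+\xi_1-X\Lambda(\xi)=\mathcal N_1,\qquad D_-\xi_2+Y\Lambda(\xi)=\mathcal N_2,\qquad (D+\epsilon)\xi_3=\mathcal N_3 .$$
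Here $\mathcal N=\mathcal N(\xi)$ is the sum of the $O(\epsilon^5)$ remainder and terms at least quadratic in $\xi$.

We first solve the linear system for a given $\mathcal N\in(\epsilon^5\mathcal A)^3$. Put
$$\xi^0=\big(D_+^{-1}\mathcal N_1,\ D_-^{-1}\mathcal N_2,\ (D+\epsilon)^{-1}\mathcal N_3\big),\qquad \eta=D^{-1}\Lambda(\xi^0).$$
Then $\xi=\xi^0+(X\eta,-Y\eta,0)$ is a solution. Indeed, $D_+(X\eta)=XD\eta$, $D_-(Y\eta)=YD\eta$ and $\Lambda(X\eta,-Y\eta,0)=0$. By Lemma 2, this defines a bounded map $(\epsilon^5\mathcal A)^3\to(\epsilon^3\mathcal A)^3$.

The quadratic terms in $\mathcal N(\xi)$ lie in $\epsilon^6\mathcal A$. So on the ball of radius $M$ in $(\epsilon^3\mathcal A)^3$, the map $\mathcal N$ into $(\epsilon^5\mathcal A)^3$ has norm $O(1+M^2/R)$ and Lipschitz constant $O((1+M)/R)$. The composite map is a contraction of this ball if $M$, and then $R_0$, are large.

The iterates starting from $0$ are holomorphic in the parameters. They have polynomial coefficients and do not depend on $R$ or $\delta$. They also converge $\epsilon$-adically, since each step gains one power of $\epsilon$. ∎

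Modulo $\epsilon$ we have $XY=0$, $D=X\partial_X-Y\partial_Y$, $r=Du$ and $D^2u=u-6u^2$. With Lemma 1(i), this determines
$$u\equiv\frac X{(1+X)^2}+\frac Y{(1+Y)^2}\pmod\epsilon. \tag{10}$$

**Lemma 4.** *On this solution, $K$ equals $4(P(\nu)-\Pi)\epsilon^k$ times a unit of $\mathcal A$.*

*Proof.* By (6), $DK=-\epsilon(k+\vartheta)K$, where $\vartheta$ is a holomorphic function vanishing at the origin. On the solution, the zero mode of $\vartheta$ lies in $\epsilon\mathcal B$. By Lemma 2, $\epsilon\vartheta=D\psi$ for some $\psi\in\mathcal A$ without constant term. Then $(D+k\epsilon)(e^\psi K)=0$, so $e^\psi K$ is a constant multiple of $\epsilon^k$.

To find the constant, give $\epsilon$ degree $2$ and $X,Y$ degree $k$. Dots will denote terms of higher degree. We have $u_{[0]}=O(\epsilon)$ and
$$r_{[0]}=u_{[0]}'+\alpha\epsilon(z_0+u_{[0]}).$$
By (P3), this is $O(\epsilon)$ for $k=1$, $O(\epsilon^2)$ for $k=2,3$, and $O(\epsilon^3)$ for $k=4$. In every case its degree exceeds $k$. Thus $r=X-Y+\cdots$.

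The second equation of (5) gives $UU_u=X+Y+\cdots$, and so $U=X+Y+\cdots$. Also $E=\nu\epsilon+\cdots$. By (P2),
$$K=r^2-U^2-V=-4XY+4P(\nu)\epsilon^k+\cdots .\qquad∎$$

### 4.3. Actual solutions

Write $\omega_0=1+\ell\epsilon+O(\epsilon^2)$. The solutions of (9) with $XY=\Pi s^{-k}$ are
$$X=a\,e^{s}s^{\ell-k/2}J(\epsilon),\qquad Y=b\,e^{-s}s^{-\ell-k/2}J(\epsilon)^{-1},\qquad ab=\Pi, \tag{11}$$
where $J=1+O(\epsilon)$ is a convergent series.

Substitute (11) in Proposition 3 and take the Borel sum of each mode. The resulting series converge locally uniformly where $s\in\Sigma^\pm$, $c_\delta|s|\ge R$ and $|X|,|Y|<\rho$. Summation commutes with products and with $\partial_s$, so we obtain a solution of (5). We call $(\nu,a,b)$ its *$\pm$-parameters*. By Lemma 4, it solves (1) exactly when $ab=P(\nu)$.

**Lemma 5.** *Fix $\theta$. There is a neighbourhood $\mathcal U$ of $0\in\mathbb C^3$ with the following property. Every solution with $(u,r,E)\in\mathcal U$ at some sufficiently large $s\in\Sigma^\pm$ has $\pm$-parameters for which, at that point,*
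$$(X,Y,\nu/s)=(x,y,\lambda)+O(|s|^{-3}). \tag{12}$$
*They depend holomorphically on the initial data. They stay constant as $s$ moves through large values in $\Sigma^\pm$ while the solution remains in $\mathcal U$.*

*Proof.* Take $R=c_\delta|s|$ and $\Pi=s^kXY$. Then (8) holds for $(X,Y,\nu/s)$ in a polydisc independent of $s$. By Proposition 3, the map from this polydisc to $(x,y,\lambda)$ is holomorphic and within $O(|s|^{-3})$ of the identity. So it is injective on a smaller polydisc, whose image contains a fixed neighbourhood of the origin.

Parameters that describe the solution at $s$ also describe it at nearby points. By injectivity they are locally constant. ∎

## 5. Proof of Theorem 1

From now on $\Pi=P(\nu)$.

### 5.1. The local tau function

Put $g=sE$. By Lemma 1(ii) and Proposition 3,
$$g=\epsilon^{-1}E_0(\Pi\epsilon^k,\nu\epsilon,\theta\epsilon,\epsilon)+E_1(X,Y,\nu\epsilon,\theta\epsilon,\epsilon)+\epsilon^2g_1,\qquad\|g_1\|=O(1).$$
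The second term has no zero mode and has norm $O(\rho)$. By Lemma 2, the last two terms add up to $Df$, where $\|f\|=O(\rho)$ and $f_{[0]}\in\epsilon\mathcal B$.

Expand $E_0(P(\lambda,\mu),\lambda,\mu,\epsilon)=\sum_{j\ge1}\mathcal E_j(\lambda,\mu,\epsilon)$ in homogeneous polynomials. Then $\mathcal E_1=\lambda$. Define
$$\phi=\mathcal E_2(\nu,\theta,1),\qquad W=s^2\sum_{j\ge3}\frac{\mathcal E_j(\nu\epsilon,\theta\epsilon,\epsilon)}{2-j},\qquad Z_*(\nu)=s^{\phi}e^{hs^2/2+\nu s}.$$
Integrating $(\log\tau)'=hs+g$ gives the first formula below. The second defines $B$.
$$\tau=Z_*\,e^{W+f},\qquad B=e^W(e^f)_{[0]}. \tag{13}$$
Since $\delta$ is arbitrary, $B$ is Borel summable in every non-real direction.

When $K=0$ we have $g'=u-\beta\epsilon g$. So (10) gives
$$f\equiv\log(1+X)+\log(1+Y)\pmod\epsilon .$$

After summation and substitution of (11), formula (13) becomes
$$\tau^\pm(\nu,a,b;s)=\sum_{n\ge0}a^nZ_n(\nu;s)+\sum_{n\ge1}b^nZ_{-n}(\nu;s),\qquad Z_0=Z^\pm . \tag{14}$$
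Each $Z_n$ is an elementary factor times a Borel sum.

### 5.2. Global convergence

Fix $(\nu_0,\theta_0)$ and a compact annulus of values of $a$, and put $b=P(\nu)/a$. Choose a large $s_0\in\Sigma^\pm$ with $|e^{s_0}s_0^{\ell}|=1$. Then (14) converges for $(s,\nu,\theta)$ near $(s_0,\nu_0,\theta_0)$ and all $a$ in the annulus.

For each value of the parameters, the sum extends to an entire function of $\log s$, by the Painlevé property. By Hartogs' lemma the extension is jointly holomorphic. Its Laurent coefficients in $a$ are therefore entire in $\log s$, and its Laurent series converges for every $\log s$. These coefficients continue $Z_n$ for $n\ge0$ and $P(\nu)^nZ_{-n}$ for $n\ge1$. The same argument applies with $a$ and $b$ exchanged.

Hence all the $Z_n$ are entire in $(\log s,\nu,\theta)$, and (14) converges absolutely and locally uniformly everywhere. This proves (a).

### 5.3. The return map

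**Proposition 6.** *For $a\ne0$,*
$$\tau^\pm\big(\nu,\,a,\,P(\nu)/a\big)=a\;\tau^\pm\big(\nu+1,\,aP(\nu+1),\,1/a\big).$$
*Moreover, $\ell(\nu+1)=\ell(\nu)-k$ and $\phi(\nu+1)-\phi(\nu)=\ell(\nu)-k/2$.*

*Proof.* Fix the parameters and a small $\rho_1>0$. For large $s$, the function $\log X$ is a coordinate, with $(\log X)'\to1$. Let $\Gamma_1$ and $\Gamma_2$ be the curves $|X|=\rho_1$ and $|X|=1/\rho_1$. Both tend to infinity in the direction $\pm i$.

On $\Gamma_1$ we have $Y\to0$. By §5.1 and dominated convergence,
$$\begin{gathered}
u=\frac X{(1+X)^2}+o(1),\qquad r=\frac{X(1-X)}{(1+X)^3}+o(1),\\
g=\nu+\frac X{1+X}+o(1),\qquad \frac{\tau^\pm}{Z_*(\nu)}=1+X+o(1).
\end{gathered} \tag{15}$$

In the variables $(u,r,g,\log(\tau/Z_*))$, the system is polynomial in $\epsilon$. At $\epsilon=0$ it reads
$$u'=r,\qquad r'=u-6u^2,\qquad g'=u,\qquad (\log(\tau/Z_*))'=g-\nu .$$
The leading terms in (15) solve this limiting system when $X'=X$.

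Each point of $\Gamma_2$ can be joined to $\Gamma_1$ by a path of bounded length that stays a fixed distance from the points where $X=-1$. By continuous dependence on data and parameters, (15) also holds on $\Gamma_2$.

For small $\rho_1$, the solution therefore lies in $\mathcal U$ along the tail of $\Gamma_2$. By Lemma 5 it has constant parameters $(\tilde\nu,\tilde a,\tilde b)$ there. Let $\tilde X,\tilde Y$ be the corresponding functions (11). Comparing (15) with (10) and (12) gives
$$\tilde X\to0,\qquad X\tilde Y\to1.$$

In the new parameters, $g=\tilde\nu-\tilde Y/(1+\tilde Y)+o(1)$. Comparison with (15) gives $\tilde\nu=\nu+1$. Next,
$$X\tilde Y=a\tilde b\,s^{\ell(\nu)-\ell(\nu+1)-k}(1+o(1))\longrightarrow1$$
along the whole curve. So the exponent vanishes and $\tilde b=1/a$. Hence $\tilde a=aP(\nu+1)$.

Finally, the two tau functions have a constant ratio. On $\Gamma_2$ it equals
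$$\frac{Z_*(\nu)(1+X)}{Z_*(\nu+1)(1+1/X)}(1+o(1))=a\,s^{\ell(\nu)-k/2+\phi(\nu)-\phi(\nu+1)}(1+o(1)).$$
So this exponent also vanishes, and the ratio is $a$. ∎

In particular, $\phi=-k\nu^2/2+\cdots$ and $\ell=\partial_\nu\phi$. Comparing Laurent coefficients in $a$ in Proposition 6 gives, for $n\ge1$,
$$Z_{n}(\nu)=P(\nu+1)^{n-1}Z_{n-1}(\nu+1),\qquad Z_{-n}(\nu)=P(\nu-1)^{n-1}Z_{1-n}(\nu-1).$$
Iterating, for all $(\nu,a,b)$ with $ab=P(\nu)$ we obtain
$$\begin{aligned}
\tau^\pm=Z^\pm(\nu)&+\sum_{n\ge1}a^n\prod_{j=1}^{n-1}P(\nu+j)^{n-j}\,Z^\pm(\nu+n)\\
&+\sum_{n\ge1}b^n\prod_{j=1}^{n-1}P(\nu-j)^{n-j}\,Z^\pm(\nu-n).
\end{aligned} \tag{16}$$

If $C(\nu)\ne0$, put
$$a=q\,C(\nu+1)/C(\nu),\qquad b=q^{-1}C(\nu-1)/C(\nu). \tag{17}$$
Then $C(\nu)$ times (16) is exactly (2). If $C(\nu)=0$, first shift $\nu$ by a large integer, which only multiplies (2) by a power of $q$. This proves (b).

The hypothesis of (d) says that $(u,r,E)\to0$ along the sequence. So (d) follows from Lemma 5, (16) and (17).

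### 5.4. The formal series

The identities between the $Z_n$ pass to their asymptotic series. So the formal version of (2) is a multiple of the formal solution (13).

To estimate the tails, apply (13) with $\nu+n_0$ in place of $\nu$. For large $n_0$, the corresponding $X$ tends to zero on the imaginary axis. Hence the part $n\ge n_0$ of (2) is asymptotic to its first term. Likewise, the part $n\le-n_0$ is asymptotic to its first term, or vanishes. Since $\operatorname{Re}\phi(\nu\pm n_0)\to-\infty$, the formal series is the complete asymptotic expansion.

For uniqueness, consider any formal solution of (1) of the form
$$s^{\tilde\phi}e^{hs^2/2+\nu s}\,T,\qquad T\in\hat{\mathcal A},\quad T_{[0]},T_{[\pm1]}=1+O(\epsilon),$$
where now $X=ae^ss^{\tilde\ell-k/2}$, $Y=be^{-s}s^{-\tilde\ell-k/2}$ and $ab\ne0$. Every series of the shape (2) has this form for generic $\nu$. Since $\hat{\mathcal A}$ is a domain and $r\neq0$, system (5) holds.

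Use Lemma 1 with arbitrarily large $N$. Solve the equations for $\lambda$, for $xy$, and for $x,y$, in that order and mode by mode. Modulo $\epsilon^{N-1}$ this gives
$$\lambda=\mathrm{const}\cdot\epsilon,\qquad xy=\mathrm{const}\cdot\epsilon^k,\qquad x=x_{[1]}X,\qquad y=y_{[-1]}Y.$$
By Lemma 1(i) and (ii), $x_{[1]}$ and $y_{[-1]}$ have constant term $1$, and the two constants are $\nu$ and $ab$. The equations for $x_{[1]}$ and $y_{[-1]}$ then determine $\tilde\ell$, and determine these series modulo $\epsilon^{N-2}$.

Thus $(\nu,a,b)$ determines $(u,r,E)$ to all orders, and the solution is that of Proposition 3. Lemma 4 gives $ab=P(\nu)$, and the formal tau function is (13). This proves (c). ∎

## 6. Proof of Theorem 2

By (13), $\log B=W+A$, where $A=\log(e^f)_{[0]}$. The function $W$ is $s^2$ times a holomorphic function of $(\nu/s,\theta/s,1/s)$. It therefore satisfies the degree bound and converges after the substitution. It remains to treat $A$.

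Write $\mathbf v=(\nu,\theta)$. Since $P$ is homogeneous of degree $k$, there is $\rho_2>0$ such that (8) holds for $|\mathbf v|\le\rho_2R$. For small $\rho$ it follows that
$$\|A(\mathbf v)\|_{\mathcal B_R}\le1\qquad\text{for every }R\ge R_0\text{ and }|\mathbf v|\le\rho_2R.$$

Let $A_j$ be the part of $A$ that is homogeneous of degree $j$ in $\mathbf v$. Cauchy's estimate gives
$$\|A_j(\mathbf v)\|_{\mathcal B_R}\le(|\mathbf v|/\rho_2R)^j .$$
Evaluating the Borel sum at $s=iR/c_\delta$ and letting $R\to\infty$ shows that $A_j\in\epsilon^j\mathbb C[[\epsilon]]$. This proves the degree bound.

System (5) is invariant under $(s,r,\theta)\mapsto(-s,-r,-\theta)$. By §5.4, $B(-\nu,-\theta;-s)=B(\nu,\theta;s)$, which proves the parity statement.

For a series $f=\sum f_i\epsilon^i$, put $\check f=\sum f_i\zeta^i/i!$. Then $|\check f(\zeta)|\le\|f\|_{\mathcal B_R}e^{R|\zeta|}$ on $S$. Let $\mathbf w=(\lambda,\mu)$. The series $A(s\mathbf w)=\sum_js^jA_j(\mathbf w)$ has transform $\sum_j\partial_\zeta^j\check A_j(\mathbf w;\zeta)$.

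Suppose that $|\zeta|<1/4$, or that $\zeta$ makes an angle greater than $2\delta$ with the real axis. Put $\varrho=1+|\zeta|$. The disc of radius $c_1\varrho$ about $\zeta$ lies in $S$, for some $c_1=c_1(\delta)\le1$. Apply Cauchy's estimate on this disc with the choice $R=R_0+j/\varrho$:
$$|\partial_\zeta^j\check A_j|\le\frac{j!}{(c_1\varrho)^j}\Big(\frac{|\mathbf w|\varrho}{\rho_2j}\Big)^je^{2R_0\varrho+2j}\le\Big(\frac{e^2|\mathbf w|}{c_1\rho_2}\Big)^je^{2R_0\varrho}.$$

For small $|\mathbf w|$, the sum over $j$ converges to a holomorphic function of $(\mathbf w,\zeta)$ with exponential growth in $\zeta$. This gives convergence of the $\mathcal F_j$ and Borel summability. The same bound allows termwise Laplace integration, which yields $A^\pm(s\mathbf w;s)$. Since $\delta$ is arbitrary, the theorem follows. ∎

## 7. Proof of Theorem 3

In row Va we have $s=t$. Substitution in the third-order equation gives $\phi=-2\nu^2$, and hence $\ell=-4\nu$.

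Both sides of (3) are holomorphic, by Theorem 1. So we may assume that $\theta$ and $\nu$ are generic, that $|\operatorname{Re}\nu|<1/20$, and that $q$ is small.

### 7.1. Shimomura's results

Consider the system
$$t\dot A_0=[A_t,A_0],\qquad t\dot A_t=[A_0,A_t]+\tfrac t2[\operatorname{diag}(1,-1),A_t].$$
Here $A_0,A_t$ have eigenvalues $\pm\Theta_0/2$, $\pm\Theta_t/2$, and $(A_0+A_t)_{11}=-\Theta_\infty/2$. Put
$$\theta_{1,2}=-\tfrac14\Theta_\infty\pm\tfrac12\Theta_0,\qquad \theta_{3,4}=\tfrac14\Theta_\infty\pm\tfrac12\Theta_t,$$
$$p=(A_t)_{11}+\tfrac14\Theta_\infty,\qquad v_+=-(A_0)_{21}(A_t)_{12},\qquad v_-=-(A_0)_{12}(A_t)_{21}.$$
Direct computation gives
$$v_+v_-=P(p),\qquad t\dot p=v_+-v_-,\qquad t\dot v_\pm=\pm\big((t-4p)v_\pm-\partial_pP(p)\big).$$
Therefore $\sigma=tp-2p^2-v_+-v_-$ solves (1), with $\dot\sigma=p$.

Define functions $\kappa_j$ by
$$t\dot\kappa_j=-p-\frac{v_-}{p-\theta_j}.$$
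Taking logarithmic derivatives shows that, with suitable integration constants,
$$v_+=e^{t+\sum\kappa_j},\qquad (A_0)_{21}=\mathrm{const}\cdot t^{\Theta_\infty/2}e^{\kappa_1+\kappa_2}. \tag{18}$$
In particular, $\sigma$ determines $(A_0,A_t)$ up to constant diagonal conjugation.

Shimomura's parameter $\sigma$ is our $-4\nu$. In his notation, set $a=-\gamma^0_-\gamma^x_+$, $b=-\gamma^0_+\gamma^x_-$ and $\gamma=\gamma_-^0$. By [S, Theorem 2.1 and Remark 2.6], for each sign there is a family of solutions, parametrized by $(\nu,a,\gamma)$, such that as $t\to\pm i\infty$
$$\begin{gathered}
p=\nu+O(|t|^{-4/5}),\qquad (A_0)_{21}\sim\gamma\,t^{\Theta_\infty/2-2\nu},\\
v_+=ae^tt^{-4\nu}+O(|t|^{-3/5}),\qquad v_-=be^{-t}t^{4\nu}+O(|t|^{-3/5}).
\end{gathered} \tag{19}$$
The estimates are locally uniform in the parameters.

These solutions have $(u,r,E)\to0$, so Lemma 5 applies. Comparing $g=\sigma/t$ and $t^2r=v_+-v_-$ with §4 shows that their $\pm$-parameters are $(\nu,a,b)$.

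By (17), $q=4\pi^2a/\prod\Gamma(1+\nu-\theta_j)$. Let $M_0$ be the monodromy matrix at $0$ of the associated linear system. It is constant along solutions for $|\arg t|<\pi$. In our notation, [S, Corollary 2.13] and the product formula in [S, Remark 2.15] give
$$e^{\pi i\Theta_\infty/2}(M_0)_{11}=\begin{cases}e^{-2\pi i\nu}(1-q)&\text{for the sign }+,\\ e^{-2\pi i\nu}&\text{for the sign }-,\end{cases} \tag{20}$$
and, for both signs,
$$(M_0)_{21}=\frac{2\pi i\,e^{-\pi i\Theta_\infty}\,\gamma}{\Gamma(1+\nu-\theta_1)\,\Gamma(1+\nu-\theta_2)} . \tag{21}$$

### 7.2. The change of parameters

Fix $\nu$ and take the solution with tau function $\mathcal T^+(\nu,q;t)$. For small $q$, choose a large real $t_0$ at which $|X|=t_0^{-2}$. Then $Y=O(t_0^{-2})$ and $t_0\in\Sigma^+\cap\Sigma^-$. By Lemma 5,
$$\mathcal T^+(\nu,q;t)=\Upsilon\,\mathcal T^-(\tilde\nu,\tilde q;t),$$
where $\Upsilon,\tilde\nu,\tilde q$ are holomorphic in $q$.

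By (12), $\tilde\nu-\nu=O(t_0^{-2})$. Evaluating (13) at $t_0$ shows that $\tilde\nu\to\nu$ and $\Upsilon\to1$ as $q\to0$. Hence (20) gives
$$\tilde\nu=\nu-\frac{\log(1-q)}{2\pi i}.$$

Continue the $\kappa_j$ from $i\infty$ to $-i\infty$ through the right half-plane, along a path that avoids their singularities. By (19) and an integration by parts,
$$\kappa_j=-\nu\log t+\log\Gamma(1+\nu-\theta_j)+c_j+o(1)\qquad(t\to i\infty)$$
for some constants $c_j$. The same holds at $-i\infty$ with $\tilde\nu$ and constants $\tilde c_j$. By (18), $q=4\pi^2e^{\sum c_j}$ and $\tilde q=4\pi^2e^{\sum\tilde c_j}$.

Equations (18) and (21) give $c_1+c_2\equiv\tilde c_1+\tilde c_2\pmod{2\pi i}$. Equation (1) is symmetric in the $\theta_j$, so the same congruence holds for every pair of indices. It follows that $\tilde q=q$ and that $c_j-\tilde c_j\in\pi i\mathbb Z$.

### 7.3. The factor $\Upsilon$

We use a variational identity of the kind developed by Its, Lisovyy and Prokhorov [ILP]. Let $\mathrm d$ denote the differential in $q$, and put
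$$\Xi=\mathrm d(\log\tau-\sigma+2p)-\sum_j(p-\theta_j)\,\mathrm d\kappa_j .$$
Applying $t\partial_t$ to the first term gives $\mathrm d(v_+-3v_--2p^2)$. Applying it to the sum gives
$$(v_+-v_-)\,\mathrm d\log v_+-4p\,\mathrm dp-4\,\mathrm dv_-+v_-\,\mathrm d\log(v_+v_-),$$
which is the same expression. So $\Xi$ does not depend on $t$.

Take $\tau=\mathcal T^+(\nu,q;t)$. As $t\to i\infty$, (13) gives
$$\log\tau-\sigma+2p=\log C(\nu)-2\nu^2\log t+2\nu^2+2\nu+o(1).$$
As $t\to-i\infty$, the same formula holds with $\tilde\nu$ in place of $\nu$ and with the additional term $\log\Upsilon$. All the estimates are locally uniform in $q$, so they may be differentiated.

The formula for the logarithmic derivative of the Barnes function gives
$$\partial_\nu\log C=-2-4\nu+\sum_j(\nu-\theta_j)\,\partial_\nu\log\Gamma(1+\nu-\theta_j).$$
All terms containing $\mathrm d\tilde\nu$ therefore cancel. Equating the two limits of $\Xi$, we get
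$$-\sum_j(\nu-\theta_j)\,\mathrm dc_j=\mathrm d\log\Upsilon-\sum_j(\tilde\nu-\theta_j)\,\mathrm d\tilde c_j .$$
Since $\mathrm d\tilde c_j=\mathrm dc_j$ and $\sum\mathrm dc_j=\mathrm d\log q$, this says
$$\mathrm d\log\Upsilon=(\tilde\nu-\nu)\,\mathrm d\log q=\frac{\mathrm d\operatorname{Li}_2(q)}{2\pi i}.$$
Together with $\Upsilon\to1$, this proves (3).

Finally, average (3) over a circle $|q|=\mathrm{const}<1$. Theorem 1(b) allows termwise integration. The terms of positive index on the right contribute nothing. The term of index $-n$ contributes $Q_n(\partial_\nu)\mathcal Z^-(\nu-n;t)$, by Taylor's formula. This proves (4). ∎
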